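\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\one{\mathbf{1}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\loss}{loss}

\begin{document}

\title{A tight Kalai-Kleitman bound for the diameter of a normal complex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Kalai-Kleitman bound $n^{O(\log d)}$ on the diameter of a $d$-dimensional
polyhedron with $n$ facets holds for all normal simplicial complexes. We show that
the true exponent for these complexes has order $\sqrt{\log d}$: their largest
diameter is always at most $n^{O(\sqrt{\log d})}$, and it is
$n^{\Theta(\sqrt{\log d})}$ when $2d \leq n \leq d^{O(1)}$.
\end{abstract}

\section{Introduction}
Consider a nonempty family of $d$-element subsets of an $n$-element set, and call
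two members {\em adjacent} if they share $d-1$ elements. The family is {\em normal}
if any two members $F$ and $G$ are joined by a path of members that all contain
$F \cap G$. Such a family consists of the maximal faces of a normal simplicial
complex; in Kalai \cite{Ka} it is called ultraconnected. Let $H(d,n)$ be the
largest diameter of the graph of a normal family, and let $\Delta(d,n)$ be the
largest diameter of a pointed $d$-dimensional polyhedron with $n$ facets. Only
simple polyhedra need to be considered (see Klee and Kleinschmidt \cite{KlK}), and
listing the $d$ facets through each vertex of a simple polyhedron gives a normal
family. Thus
\[
\Delta(d,n) \leq H(d,n).
\]

It is convenient to work with something more general. A {\em complex} $K$ is a
nonempty family of subsets of a finite ground set, its {\em faces}, that is closed
under taking subsets. The {\em link} of a face $S$ is
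$\lk_K S := \{Y : Y \cap S = \emptyset,\ Y \cup S \in K\}$. A sequence
$K_1,\dots,K_T$ of complexes is {\em convex} if $K_i \cap K_l \subseteq K_j$
whenever $i \leq j \leq l$. It is {\em layered} if, in addition, no set is a
maximal face of two of the complexes. Let $\ell(d,n)$ be the greatest length $T$ of
a layered sequence on $n$ elements whose faces have size at most $d$. The connected
layer families of Eisenbrand, H\"{a}hnle, Razborov, and Rothvo{\ss} \cite{EHRR} are
the layered sequences whose maximal faces all have size $d$, and the growth of
$\ell(n,n)$ was the main problem of the Polymath~3 project \cite{Po}. If we sort
the members of a normal family by their distance from a fixed member, the classes
generate a layered sequence. Hence
\[
H(d,n) < \ell(d,n).
\]

Kalai and Kleitman \cite{KK} proved that $\Delta(d,n) \leq n^{\log(d)+2}$, and it
is shown in \cite{EHRR} that their argument needs only a connected layer family.
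Todd \cite{To} lowered the bound to $(n-d)^{\log(d)}$. Sukegawa \cite{Su} and then
Liu, Ge, and Ye \cite{LGY} subtracted multiples of $\log\log d$ from the exponent,
and the latter authors also halved it for $n-d = \Theta(d)$. Benedetti and Menara
\cite{BM} carried Todd's idea over to normal complexes. In all these general bounds
the exponent has order $\log d$. In the other direction, Santos \cite{Sa1} refuted
the Hirsch conjecture, and \cite{EHRR} contains connected layer families of length
$\Omega(n^2/\log n)$. H\"{a}hnle conjectured that such families have at most
quadratic length; see the survey \cite{Sa2}. Very recently OpenAI has announced
polytopes whose diameters grow faster than every power of the number of facets. (We
know of this work only from the account in Chen and Wiebe \cite{CW}, which gives no
rate of growth.)

We determine $\log H(d,n)$ up to a constant factor, in a range that includes every
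$n$ polynomial in $d$. The larger part of the work is a construction, which gives
$H(d,2d) \geq 2^{\Omega((\log d)^{3/2})}$. The matching upper bound applies to
polyhedra as well. We do not claim that our examples come from polyhedra, so the
order of $\log \Delta(d,n)$ remains open. The examples do show that the order
$\sqrt{\log d}$ of the exponent cannot be lowered by any argument which, like that
of Kalai and Kleitman, uses only the connectivity of the graphs of faces.

\section{Result}

\begin{theorem}
There are absolute constants $c_1,c_2 > 0$ with the following properties. Let
$m := \min\{d,n-d\} \geq 2$.
\begin{itemize}
\item[(a)] If $\log(n-d) \leq (\log d)^{4/3}$, then
$H(d,n) \geq (n-d)^{c_1\sqrt{\log m}}$.
\item[(b)] In all cases, $\Delta(d,n) \leq H(d,n) \leq (n-d)^{c_2\sqrt{\log m}}$.
\end{itemize}
Moreover, $\ell(n,n) = 2^{\Theta((\log n)^{3/2})}$.
\end{theorem}

\noindent
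(We write $\log$ for the binary logarithm, $\ln$ for the natural one, and $[r]$ for
$\{1,\dots,r\}$. Pairs of indices are ordered lexicographically.)

Part (a) rests on Lemmas \ref{curves}--\ref{normal}. We use plane curves to build a
{\em switch}: a convex sequence of length $2^{k^2}$ whose maximal faces are large
or small according to one binary digit of the index. A switch has $2^{O(k^2)}$
elements, but a random sample of only $2^{O(k)}$ of them is enough to read it. This
lets us multiply the length of a sequence by $2^{k^2}$ while multiplying its ground
set by only $2^{O(k)}$. Part (b) rests on Lemmas \ref{container} and
\ref{recursion}.

A {\em board} is a finite set $C \times \Sigma$. Its {\em columns} are the sets
$\{c\} \times \Sigma$, and the elements of $\Sigma$ are its {\em symbols}. In a
complex {\em on a board}, each face is required to have at most one element in each
column. The {\em density} of a face is the fraction of the columns that it fills,
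and its {\em deficit} is the number of columns that it leaves empty.

In the first three lemmas, $k$ is a sufficiently large integer, $D := 2^k$, $p$ is
a prime with $2^{13k} < p < 2^{13k+1}$, and $\F$ is the field with $p$ elements. We
need the Weil bound for possibly singular curves \cite{AP}: an absolutely
irreducible projective plane curve of degree $q$ over $\F$ has at least
$p+1-(q-1)(q-2)\sqrt{p}$ points over $\F$.

\begin{lemma}\label{curves}
On a board with $8p$ columns and symbol set $\F$ there are complexes
$B_j \subseteq G_{j,\alpha}$, for $j \in [D]$ and $\alpha \in \F$, such that:
\begin{itemize}
\item[(i)] if $(j,\alpha) \neq (j',\alpha')$ and $j \leq l \leq j'$, then
$G_{j,\alpha} \cap G_{j',\alpha'} \subseteq B_l$;
\item[(ii)] every face of $B_j$ has density at most $2^{-10k}$;
\item[(iii)] every maximal face of $G_{j,\alpha}$ has density at least $2^{-8}$.
\end{itemize}
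\end{lemma}

\begin{proof}
For $f \in \F[x,y]$, let $f^{(i)}$ be the homogeneous part of degree $i$, and call
$f^{(\deg f)}$ the leading form. For $I \subseteq [D]$ put
$\pi_I := \prod_{i \in I}(y-ix)$. By a {\em curve} we mean a polynomial $g$,
irreducible over $\F$, whose leading form is $\pi_I$ for some nonempty $I$. Its
{\em type} is $\max I$, and its points are its zeros in $\F^2$.

Every curve is absolutely irreducible. Indeed, its irreducible factors over the
algebraic closure can be scaled to have leading forms $\pi_J$ with disjoint sets
$J$. The Frobenius map permutes these factors and fixes their leading forms, so it
fixes each factor, and there can be only one. A curve has at most $D$ points at
infinity, so by the Weil bound it has at least $p/2$ points in $\F^2$.

{\em The board.} Assign the points of $\F^2$ independently and uniformly to $2p$
classes. A given class receives more than $p$ points with probability at most
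$e^{-p/6}$. A given curve meets fewer than $p/16$ classes with probability at most
$2^{2p}\,32^{-p/2} = 2^{-p/2}$, and there are at most $p^{(D+1)^2} = 2^{o(p)}$
curves. Fix an assignment in which none of these events occurs. Take four copies of
$\F^2$, indexed by $h \in \Z/4\Z$. The $8p$ classes will be the columns, the points
of each class being identified with distinct symbols. The remaining symbols are
never used. Thus a face will be a quadruple $X = (X_0,X_1,X_2,X_3)$ of subsets of
$\F^2$.

{\em Labels.} For $q \in [D]$, let $W_q$ be the affine space of polynomials with
leading form $\pi_{[q]}$, and define the {\em label} of $f \in W_q$ to be
$f^{(q-1)}(1,q)$. Each $f \in W_q$ is a product of at most $D$ distinct curves,
exactly one of which has type $q$. Let this one be $g$, with leading form $\pi_I$.
Since $\pi_I(1,q) = 0$, the label of $f$ equals
\begin{equation}\label{label}
g^{(|I|-1)}(1,q)\cdot \pi_{[q] \setminus I}(1,q).
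\end{equation}
In particular it depends only on $g$.

For $Y \subseteq \F^2$, let $\Lambda_q(Y)$ be the set of labels of those
$f \in W_q$ that vanish on $Y$. As the label is an affine function of $f$, this set
is empty, a single element, or all of $\F$. Call $Y$
\begin{itemize}
\item {\em light} if no curve contains more than $D^2$ of its points;
\item {\em $q$-admissible} if $\Lambda_q(Y) \neq \emptyset$ and no curve of type
other than $q$ contains more than $D^2$ of its points;
\item {\em $q$-open} if it is $q$-admissible and $\Lambda_q(Y) = \F$.
\end{itemize}
All three properties pass to subsets, and we note two facts about them.

First, a $q$-open set is light. For if a curve $g$ of type $q$ contains more than
$D^2$ points of $Y$, then by B\'{e}zout's theorem $g$ divides every $f \in W_q$
vanishing on $Y$, and (\ref{label}) leaves only one label.

Second, if $\Lambda_{q'}(Y) \neq \emptyset$ and $q' < q$, then $\Lambda_q(Y) = \F$.
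To see this, multiply a member of $W_{q'}$ that vanishes on $Y$ by
$(y-qx+a)\prod_{q'<i<q}(y-ix)$. By (\ref{label}) the product has label $(q-1)!\,a$,
and $a \in \F$ is arbitrary. Products of lines show in the same way that the empty
set is $q$-open for every $q$.

{\em The complexes.} Put $q_h(j) := j$ for even $h$ and $q_h(j) := D+1-j$ for odd
$h$. We say that $X_h$ is admissible or open {\em at $j$} if it is so for
$q = q_h(j)$. Consider the quadruples $X$ that have at most one point in each
column and have all four parts admissible at $j$. Let $B_j$ consist of those in
which all four parts are light and at least three are open at $j$. Let
$G_{j,\alpha}$ consist of those for which there is an $h$ such that
\begin{equation}\label{cycle}
\alpha \in \Lambda_{q_h(j)}(X_h), \qquad X_{h-1} \mbox{ is light}, \qquad
X_{h+1} \mbox{ and } X_{h+2} \mbox{ are open at } j.
\end{equation}
These are complexes. If $X \in B_j$, choose $h$ so that the parts other than
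$X_{h-1}$ are open; then (\ref{cycle}) holds for all $\alpha$. So
$B_j \subseteq G_{j,\alpha}$.

To prove (i), let $X \in G_{j,\alpha} \cap G_{j',\alpha'}$. Suppose first that
$j = j'$ and $\alpha \neq \alpha'$, and let (\ref{cycle}) hold with $h$ and $h'$
respectively. If $h' = h$, then $X_h$ has two labels and so is open. If $h' = h+1$,
then $X_h$ is light and the other three parts are open; the case $h' = h-1$ is
symmetric. If $h' = h+2$, then all four parts are open. In each case $X \in B_j$.

Now suppose that $j < j'$. Each part is $q$-admissible for two values of $q$, and
hence light. By the second fact above, the even parts are open at every $l > j$,
and the odd parts are open at every $l < j'$. This gives $X \in B_l$ for
$j < l < j'$. At $l = j$ both odd parts are open, and by (\ref{cycle}) so is one
even part. Thus $X \in B_j$, and symmetrically $X \in B_{j'}$.

A light admissible set is covered by $D$ curves, so it has at most $D^3$ points.
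This gives (ii), because $4D^3/(8p) \leq 2^{-10k}$.

For (iii), let $X \in G_{j,\alpha}$ satisfy (\ref{cycle}), and let $q := q_h(j)$.
Choose $f \in W_q$ with label $\alpha$ that vanishes on $X_h$, and let $g$ be its
factor of type $q$. Let $Y$ be the set of points of $g$ at which $f/g$ is nonzero.
By B\'{e}zout's theorem, $Y$ meets at least $p/16 - D^2 \geq p/32$ classes. The set
$X_h \cup Y$ is $q$-admissible: $f$ vanishes on it, the other factors of $f$ have
gained no points, and a curve that does not divide $f$ contains at most $D^2$ zeros
of $f$. So we may add to $X_h$ one point of $Y$ in each class that $Y$ meets and
$X_h$ does not. The result is a face of $G_{j,\alpha}$ that fills at least $p/32$
of the $8p$ columns.
\end{proof}

For $0 \leq t < 2^{k^2}$, let $t_1,\dots,t_{k^2}$ be the binary digits of $t$.

\begin{lemma}\label{switch}
For each $i \in [k^2]$ and $b \in \{0,1\}$ there is a convex sequence
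$(P^{i,b}_t)$, $0 \leq t < 2^{k^2}$, on a board with $(8p)^k$ columns and symbol
set $\F$, such that every maximal face of $P^{i,b}_t$ has density at least
$2^{-8k}$ if $t_i = b$, and at most $k\,2^{-10k}$ if $t_i \neq b$.
\end{lemma}

\begin{proof}
We describe an operation on a convex sequence $(K_\tau)$ on a board with symbol set
$\F$. It depends on a set $J \subseteq [D]$. Replace each column $c$ by a copy of
the board of Lemma \ref{curves}, and write $S^c$ for the part of a set $S$ in this
copy. Call a set $R$ on the old board a {\em $j$-witness} for $S$ if
\begin{itemize}
\item $S^c \in G_{j,\alpha}$ whenever $(c,\alpha) \in R$;
\item $S^c \in B_j$ whenever $R$ leaves $c$ empty;
\item $R = \emptyset$ in case $j \notin J$.
\end{itemize}
For $j \in [D]$, let $K'_{j,\tau}$ be the complex of all $S$ that have a
$j$-witness in $K_\tau$.

The new sequence is convex. Indeed, let $S \in K'_{j,\tau} \cap K'_{j',\tau'}$,
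with witnesses $R$ and $R'$. If $j < j'$, then by Lemma \ref{curves}(i) the empty
set is an $l$-witness for all $j \leq l \leq j'$. If $j = j'$, the same statement
shows that $R \cap R'$ is a $j$-witness, and this set lies in every complex from
$K_\tau$ to $K_{\tau'}$.

Suppose $j \in J$ and the maximal faces of $K_\tau$ have density at least $\gamma$.
Since $B_j \subseteq G_{j,\alpha}$, any witness can be enlarged to a maximal face
of $K_\tau$. By Lemma \ref{curves}(iii), the maximal faces of $K'_{j,\tau}$ then
have density at least $2^{-8}\gamma$. On the other hand, by Lemma
\ref{curves}(ii), the density of a face exceeds that of its witness by at most
$2^{-10k}$. In particular it is at most $2^{-10k}$ if $j \notin J$.

Start with the sequence of length one on a single column, in which every singleton
is a face, and apply the operation $k$ times. The index $j$ introduced by each
application supplies one digit $j-1$ of $t$ in base $D$. In the application that
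determines $t_i$, let $J$ be the set of those $j$ that make $t_i = b$. In all the
others let $J = [D]$. Both bounds follow from the previous paragraph.
\end{proof}

Say that a convex sequence has {\em parameters} $(T,N,A,s,e)$ if it has length $T$,
it lies on a board with $N$ columns and $A$ symbols, every face belonging to two of
its complexes has deficit at least $s$, and every maximal face of each of its
complexes has deficit at most $e$.

The next lemma is the heart of the construction. The size of the switches enters
only the last parameter, and only additively. The sums in its proof play the role
of the disjoint covering designs in \cite{EHRR}.

\begin{lemma}\label{compose}
If there is a convex sequence with parameters $(T,N,A,s,e)$, where
$1 \leq s \leq N \leq 2^{16k^2}$, then for some $A' \leq 2^{23k}A$ there is one
with parameters
\[
(2^{k^2}T,\ k^5N,\ A',\ s,\ e+2^{15k^2}).
\]
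\end{lemma}

\begin{proof}
Let $(K_\tau)$ be the given sequence, with symbol set $\Z/A\Z$. Replace each column
$c$ by a {\em block} of $k^5$ columns $(c,i,\rho)$, where $i \in [k^2]$ and
$\rho \in [k^3]$. To each new column attach a list of $2^{9k}$ columns of the board
of Lemma \ref{switch}; the lists will be chosen below. The new symbols are the
quadruples
\[
(b,u,y,a) \in \{0,1\} \times [2^{9k}] \times \F \times \Z/A\Z,
\]
so there are at most $2^{23k}A$ of them. In column $(c,i,\rho)$, such a symbol
{\em names} an element of the board of $P^{i,b}$, namely the symbol $y$ in the
$u$th column of the list.

Let $S$ have at most one element in each new column. A block is {\em full} if $S$
fills all its columns. A full block $c$ {\em elects} $t$ if, for every $i$, more
than half of the columns $(c,i,\rho)$ hold a symbol with $b = t_i$. Let $R(S)$ be
the set of pairs $(c,\alpha)$ such that block $c$ is full and $\alpha$ is the sum
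of the components $a$ of its symbols. For $0 \leq t < 2^{k^2}$, let $K'_{t,\tau}$
consist of those $S$ for which
\begin{itemize}
\item[(A)] for all $i$ and $b$, the elements of the board of $P^{i,b}$ named by $S$
form a face of $P^{i,b}_t$;
\item[(B)] every full block elects $t$;
\item[(C)] $R(S) \in K_\tau$.
\end{itemize}
These conditions pass to subsets.

Suppose $S$ belongs to $K'_{t,\tau}$ and $K'_{t',\tau'}$, where
$(t,\tau) < (t',\tau')$. If $t < t'$, then $S$ has no full block, since a block
elects at most one value. So (B) and (C) hold at all indices, (A) holds from $t$ to
$t'$, and the deficit of $S$ is at least $N \geq s$. If $t = t'$, then $R(S)$ lies
in every complex from $K_\tau$ to $K_{\tau'}$, and at least $s$ blocks are not
full. Thus the new sequence is convex and has the fourth parameter claimed.

It remains to choose the lists so that maximal faces have small deficit. A
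{\em state} consists of a value $t$ and, for all $i$ and $b$, a maximal face of
$P^{i,b}_t$. As $(8p)^kp \leq 2^{14k^2}$, there are fewer than $2^E$ states, where
$E := 4k^2\,2^{14k^2}$. Given a state, call a symbol in a new column
{\em available} if it names an element of the corresponding maximal face. Call a
block $c$ {\em good} if each of its columns has an available symbol and, for every
$i$, fewer than half of the columns $(c,i,\rho)$ have an available symbol with
$b \neq t_i$. Call it {\em bad} otherwise.

Choose all entries of all lists independently and uniformly, and fix a state. By
Lemma \ref{switch}, a column has no available symbol with probability at most
$(1-2^{-8k})^{2^{9k}} \leq \exp(-2^k)$. It has an available symbol with
$b \neq t_i$ with probability at most $2^{9k}k\,2^{-10k} \leq 1/16$. So the blocks
are bad independently, each with probability at most
\[
k^5\exp(-2^k) + k^2\,2^{k^3}16^{-k^3/2} \leq \frac{1}{2N}.
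\]
The probability that at least $E$ blocks are bad is therefore at most
$\binom{N}{E}(2N)^{-E} \leq 2^{-E}$. Hence we can fix the lists so that, in every
state, fewer than $E$ blocks are bad.

Now let $S \in K'_{t,\tau}$. By (A), there is a state with this value of $t$ in
which all symbols of $S$ are available. Extend $R(S)$ to a maximal face $R$ of
$K_\tau$. In each good block $c$ that is not yet full, add available symbols as
follows. If $R$ leaves $c$ empty, fill all but one of the empty columns. If
$(c,\alpha) \in R$, fill all of them so that the components $a$ in the block sum to
$\alpha$; this is possible because availability does not depend on $a$. A good
block full of available symbols elects $t$, so the enlarged set satisfies (A), (B),
and (C). Its deficit is at most $e + k^5E \leq e + 2^{15k^2}$.
\end{proof}

Next we turn a connected layer family into a normal family, at polynomial cost.

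\begin{lemma}\label{normal}
If there is a layered sequence $K_1,\dots,K_T$ on $v$ elements whose maximal faces
all have size $w \geq 1$, then $H((w+1)w,(w+2)v) \geq T-1$.
\end{lemma}

\begin{proof}
Take $M := w+2$ disjoint copies of the ground set, numbered $i = 0,\dots,M-1$. For
$M \leq u \leq MT$, let $J_u$ be the complex of all sets whose part in copy $i$
belongs to $K_{\lfloor (u+i)/M \rfloor}$ for every $i$. This sequence is convex,
its maximal faces have size $Mw$, and from $J_u$ to $J_{u+1}$ the condition changes
in just one copy. Our family consists of all sets of size $d := (M-1)w$ that belong
to some $J_u$.

Let $F \in J_u$ and $G \in J_{u'}$ be members with $u \leq u'$, and put
$S := F \cap G$. Extend $F$ to a maximal face of $J_u$. By convexity, we can pass
to maximal faces of $J_{u+1},\dots,J_{u'}$ in turn, always containing $S$ and
changing one copy at each step. Further changes of one copy at a time, within
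$J_{u'}$, lead to a maximal face containing $G$. Consecutive faces in this chain
have at least $d$ common elements, including $S$, so they contain a common member
that contains $S$. Within one face of the chain, the $d$-subsets containing $S$
form a connected graph. Hence the family is normal.

If $F \in J_u$ and $G \in J_{u'}$ are equal or adjacent, then
$|F \cap G| \geq Mw - (w+1)$, so $F \cap G$ has $w$ elements in some copy $i$. A
set of size $w$ lies in at most one $K_t$. So
$\lfloor (u+i)/M \rfloor = \lfloor (u'+i)/M \rfloor$, and $|u-u'| < M$. Thus a path
from a member in $J_M$ to a member in $J_{MT}$ has at least $T-1$ steps.
\end{proof}

We turn to the upper bound. As in \cite{KK}, we look for a face that occurs near
both ends of a sequence and pass to its link. Kalai and Kleitman gain one element
in this way; we will gain many at once.

Let $V$ be a ground set of size $n \geq 1$, let $k$ now be any positive integer,
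and put
\[
\epsilon := \frac{1}{10\cdot 20^k}, \qquad \theta := \epsilon^3, \qquad
\Gamma := \theta^{-3}.
\]
For a complex $K$ on $V$ and $\lambda \in \R_{\geq 0}^V$, let
$Z_K(\lambda) := \sum_{S \in K}\prod_{v \in S}\lambda_v$, which is at least $1$.
For $\mu > 0$ and $U \subseteq V$, with indicator vector $\one_U$, let
\[
\loss_K(U,\mu) := \mu|U| - \ln Z_K(\mu\one_U).
\]
If the elements of $U$ are given independent Poisson multiplicities of mean $\mu$,
then $\exp(-\loss_K(U,\mu))$ is the probability that the resulting multiset is a
face of $K$, with no repetitions. This event is decreasing. So the loss is
nonnegative, non-decreasing in $U$, and non-increasing in $K$. By Harris's
inequality \cite{Ha}, decreasing events in a product space are nonnegatively
correlated, which gives
\begin{equation}\label{harris}
\loss_{K' \cap K''}(U,\mu) \leq \loss_{K'}(U,\mu) + \loss_{K''}(U,\mu).
\end{equation}

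Call $U$ {\em $\mu$-free} in $K$ if $\loss_K(U,\mu) \leq \theta\mu n$, and define
\[
\kappa_K(\mu) := \max\bigl(\,|U_1 \cup \dots \cup U_a| - a\epsilon n\,\bigr),
\]
where the maximum is over all $a \geq 0$ and all $\mu$-free sets $U_1,\dots,U_a$.
Then $0 \leq \kappa_K(\mu) \leq n$, and a maximizing family has
$a \leq 1/\epsilon$. The following lemma says that, after a few free sets are
removed, not many faces remain. Its proof adapts the hard-core container argument
of Campos and Samotij \cite{CS}.

\begin{lemma}\label{container}
For every complex $K$ on $V$ and every $\mu > 0$, there is a set $W$ with
$|W| \leq 2\kappa_K(\mu)$ and
$\ln Z_K(\Gamma\mu\one_{V \setminus W}) \leq 3\epsilon\Gamma\mu n$.
\end{lemma}

\begin{proof}
Let $W$ be the union of a maximal family of disjoint $\mu$-free sets, each of size
greater than $2\epsilon n$. Then $\kappa_K(\mu) \geq |W|/2$, and every $\mu$-free
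set disjoint from $W$ has size at most $2\epsilon n$.

Consider any complex $L \subseteq K$ and any $Y \subseteq V \setminus W$, and put
$Z := Z_L(\mu\one_Y)$. For $v \in Y$ we have $Z = Z_0 + \mu Z_1$, where
$Z_0 := Z_L(\mu\one_{Y \setminus \{v\}})$ and $Z_1 \leq Z_0$ is the same quantity
for $\lk_L\{v\}$. (If $\{v\} \notin L$, then $Z_1 := 0$.) Let $X$ be a random face
of $L$ contained in $Y$, chosen with probability $\mu^{|X|}/Z$. Then $v \in X$ with
probability $r := \mu Z_1/Z$. We have $\mathbb{E}|X| \leq \ln Z$ by induction on
$|Y|$, because conditioning on whether $v \in X$ gives
\[
\mathbb{E}|X| \leq r + \ln Z_0 = r + \ln(1-r) + \ln Z \leq \ln Z.
\]

Put $M := 1 + \theta^{-1}\ln\Gamma$. We claim that, for all such $L$ and $Y$,
\begin{equation}\label{claim}
Z_L(\Gamma\mu\one_Y) \leq \exp(2\epsilon\Gamma\mu n)\,Z^M.
\end{equation}
This is clear if $|Y| \leq 2\epsilon n$, and we again use induction on $|Y|$. A
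larger $Y$ is not $\mu$-free in $K$, and hence not in $L$. Therefore
$\mathbb{E}|X| \leq \ln Z < (1-\theta)\mu|Y|$, and some $v \in Y$ has
$Z_1 < (1-\theta)Z$. By the inductive hypothesis, the left side of (\ref{claim}) is
at most $\exp(2\epsilon\Gamma\mu n)$ times
\[
Z_0^M + \Gamma\mu Z_1^M
\leq Z^{M-1}\bigl(Z_0 + \Gamma(1-\theta)^{M-1}\mu Z_1\bigr) \leq Z^M.
\]
This proves the claim. The lemma is the case $L = K$, $Y = V \setminus W$, since
$\ln Z \leq \mu n$ and $M \leq \theta^{-2} \leq \epsilon\Gamma$.
\end{proof}

\begin{lemma}\label{recursion}
For all positive integers $d$, $n$, and $k$, and with absolute implied constants,
\[
\ell(d,n) \leq 2^{O(k^2)}\,d^{O(1)}\,\ell(d,\lfloor n/2^k \rfloor).
\]
\end{lemma}

\begin{proof}
All complexes in this proof are on $V$ and have faces of size at most $d$. Put
$Q := (d^2/\theta^3)^{1/k}$ and $\mu_i := Q^i\theta/n$ for $0 \leq i \leq k$. We
first look at the two extreme scales.

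At scale $\mu_0$, the set $U$ of all elements that occur in faces of $K$ is free.
Indeed, with $x := \mu_0|U| \leq \theta$, its loss is at most
$x - \ln(1+x) \leq \theta^2 = \theta\mu_0 n$. So at most
$\kappa_K(\mu_0) + \epsilon n$ elements occur in $K$. At scale $\mu_k$, we have
$\mu_k n = d^2/\theta^2$, and so for every $U$,
\[
\ln Z_K(\mu_k\one_U) \leq d\ln(1+\mu_k n) \leq d\sqrt{\mu_k n} = \theta\mu_k n.
\]
Hence $\mu_k$-free sets have size at most $2\theta n \leq \epsilon n$, and
$\kappa_K(\mu_k) = 0$.

Define
\[
\Psi(K) := \sum_{i=0}^{k-1}10^i\kappa_K(\mu_i),
\]
and for $\psi \geq 0$ let $\phi(\psi)$ be the greatest length of a layered sequence
whose union $K$ has $\Psi(K) \leq \psi$. The complex $\{\emptyset\}$ shows that
$\phi(\psi) \geq 1$. We have $\phi(10^kn) = \ell(d,n)$, and the remark on $\mu_0$
gives $\phi(n/2^{k+1}) \leq \ell(d,\lfloor n/2^k \rfloor)$. We will show that
\begin{equation}\label{step}
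\phi(\psi) \leq 8k\Gamma Q\epsilon^{-2}\,\phi(0.9\psi)
\qquad \mbox{for } \psi \geq n/2^{k+1}.
\end{equation}
The factor here is $2^{O(k)}d^{2/k}$, so $O(k)$ applications of (\ref{step}) prove
the lemma.

Let $K_1,\dots,K_T$ be layered, with union $K$ and $\Psi(K) \leq \psi$. Write
$\kappa_i := \kappa_K(\mu_i)$ and $h := \phi(0.9\psi)+1$. For $0 \leq i < k$, let
$W_i$ be the set given by Lemma \ref{container} for $K$ and $\mu_{i+1}$, so that
$|W_i| \leq 2\kappa_{i+1}$.

We carry out $\lfloor T/(2h) \rfloor$ rounds. They maintain a face $S$ of $K$,
initially empty, and nonnegative vectors $\lambda^i$ for $0 \leq i < k$, initially
$\Gamma\mu_{i+1}\one_{V \setminus W_i}$, whose entries only decrease. Let
$\sigma_i$ be the total amount subtracted so far from the entries of $\lambda^i$.
After $j$ rounds, $S$ will lie in $K_t$ for all $t$ with $jh < t \leq T-jh$, and
for every $i$ we will have
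\begin{equation}\label{budget}
\ln Z_{\lk_K S}(\lambda^i) + \sigma_i/2 \leq 3\epsilon\Gamma\mu_{i+1}n.
\end{equation}
Both statements hold at the start.

Suppose $j < \lfloor T/(2h) \rfloor$ rounds have been completed. The links of $S$
in the complexes $K_t$, $jh < t \leq T-jh$, form a layered sequence of length at
least $2h$. Let $K'$ be the union of its first $h$ terms and $K''$ the union of its
last $h$ terms. These are subcomplexes of $\lk_K S \subseteq K$, and by the choice
of $h$ both have $\Psi > 0.9\psi$. Define $\kappa'_i$ and $\kappa''_i$ from them in
the obvious way. Since $\kappa_k = 0$,
\[
\sum_{i=0}^{k-1}10^i(\kappa'_i + \kappa''_i - \kappa_i - 2\kappa_{i+1})
\geq 1.8\psi - \psi - 0.2\psi = 0.6\psi.
\]
The weights sum to less than $10^k/9$, so we can fix an $i$ with
\[
\kappa'_i + \kappa''_i - \kappa_i - 2\kappa_{i+1}
\geq 5.4\psi/10^k \geq 27\epsilon n.
\]

Take families of $\mu_i$-free sets attaining $\kappa'_i$ and $\kappa''_i$, with
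unions $U'$ and $U''$. All these sets are $\mu_i$-free in $K$. Using the two
families together in the definition of $\kappa_i$, we get
$|U' \cap U''| \geq \kappa'_i + \kappa''_i - \kappa_i$. So
$(U' \cap U'') \setminus W_i$ has at least $27\epsilon n$ elements.

By (\ref{budget}), $\sigma_i \leq 6\epsilon\Gamma\mu_{i+1}n$. An element
$v \notin W_i$ with $\lambda^i_v < \mu_i$ contributes more than
$\Gamma\mu_{i+1}/2$ to $\sigma_i$, so there are at most $12\epsilon n$ such
elements. This leaves at least $15\epsilon n$ elements of $U' \cap U''$ with
$\lambda^i_v \geq \mu_i$. Each of the two families has at most $1/\epsilon$
members. Hence there is a set $U$ of at least $15\theta n$ of these elements that
lies in one member of each family. By (\ref{harris}),
\[
\ln Z_{K' \cap K''}(\mu_i\one_U) \geq \mu_i|U| - 2\theta\mu_i n \geq \mu_i|U|/2.
\]

Expanding the products in the definition of $Z$ gives
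\[
Z_{\lk_K S}(\lambda^i) = \sum_{Y \in \lk_K S,\ Y \subseteq U}
\mu_i^{|Y|}\,Z_{\lk_K(S \cup Y)}(\lambda^i - \mu_i\one_U).
\]
Keeping only the terms with $Y \in K' \cap K''$, we find such a $Y$ with
\[
\ln Z_{\lk_K(S \cup Y)}(\lambda^i - \mu_i\one_U)
\leq \ln Z_{\lk_K S}(\lambda^i) - \mu_i|U|/2.
\]
Replace $S$ by $S \cup Y$ and $\lambda^i$ by $\lambda^i - \mu_i\one_U$. This
preserves (\ref{budget}) for the chosen $i$, and also for the other indices,
because the link can only shrink. The new $S$ lies in one of the first $h$ and one
of the last $h$ complexes of the current range. By convexity it lies in $K_t$ for
$(j+1)h < t \leq T-(j+1)h$. The round is complete.

Each round raises some $\sigma_i$ by at least $15\theta\mu_i n$, while $\sigma_i$
never exceeds $6\epsilon\Gamma Q\mu_i n$. Therefore
$\lfloor T/(2h) \rfloor \leq k\Gamma Q\epsilon^{-2}$. As $h \leq 2\phi(0.9\psi)$,
this gives (\ref{step}).
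\end{proof}

\noindent
{\bf Proof of the theorem:}
We begin with (a). The hypothesis implies $\log(n-d) \leq (\log m)^{4/3}$. The sets
of $d$ consecutive integers in $[n]$ form a normal family of diameter $n-d$, so by
taking $c_1$ small we may assume that $m$ is large. Put
\[
k := \left\lfloor \sqrt{(\log m)/60} \right\rfloor, \qquad
L := \left\lfloor \frac{\log(n-d)}{60k} \right\rfloor, \qquad
s := L\,2^{15k^2} + 1.
\]
Then $k \leq L = O(k^{5/3})$, and hence $N := s\,k^{5L} \leq 2^{16k^2}$.

The complex of all subsets of a board with $s$ columns and one symbol is a sequence
with parameters $(1,s,1,s,0)$. Applying Lemma \ref{compose} to it $L$ times gives
a convex sequence with parameters
\[
(2^{k^2L},\ N,\ A,\ s,\ s-1), \qquad A \leq 2^{23kL}.
\]
Let $w := N-s+1$. Every maximal face has size at least $w$, and no face of size $w$
lies in two of the complexes. So discarding the faces of size greater than $w$
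leaves a layered sequence whose maximal faces all have size $w$. By Lemma
\ref{normal}, $H(d_0,n_0) \geq 2^{k^2L}-1$, where
\[
d_0 = (w+1)w \leq 2^{33k^2} \leq d, \qquad
n_0 = (w+2)NA \leq 2^{33k^2+23kL} \leq n-d.
\]
Adding the same $d-d_0$ new elements to all members of a normal family preserves
both its graph and its normality. Thus $H(d,n) \geq 2^{k^2L}-1$. Since
$k^2L \geq k\log(n-d)/120$, part (a) follows.

For (b), take $k := \lceil \sqrt{\log d}\,\rceil$ in Lemma \ref{recursion}, so that
the factor there is $d^{O(1)}$. After at most $1 + (\log n)/k$ applications we
reach $\ell(d,0) = 1$. Hence
\begin{equation}\label{upper}
H(d,n) < \ell(d,n) \leq n^{O(\sqrt{\log d})} \qquad \mbox{for } 2 \leq d \leq n.
\end{equation}
If $n \geq 2d$, then $m = d$ and $n \leq (n-d)^2$, so (b) holds. If $n < 2d$, then
$m = n-d$, and any two members of a normal family contain a common set $S$ of size
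$d-m$. Deleting $S$ from the members that contain it gives a normal family of
$m$-sets on $2m$ elements. So $H(d,n) \leq H(m,2m)$, and (b) again follows from
(\ref{upper}).

Finally, $\ell(n,n) \leq 2^{O((\log n)^{3/2})}$ by (\ref{upper}), and for large $n$
part (a) gives
$\ell(n,n) > H(\lfloor n/2 \rfloor,n) \geq 2^{\Omega((\log n)^{3/2})}$.
\qed

\begin{thebibliography}{99}

\bibitem{AP} Y.~Aubry and M.~Perret, A Weil theorem for singular curves, in
{\em Arithmetic, Geometry and Coding Theory (Luminy, 1993)}, de Gruyter, Berlin,
1996, 1--7.

\bibitem{BM} B.~Benedetti and G.~Menara, Diameter bounds for complexes that are
close to flag or close to normal, arXiv:2611.08071, 2026.

\bibitem{CS} M.~Campos and W.~Samotij, Towards an optimal hypergraph container
lemma, arXiv:2406.06617, 2024.

\bibitem{CW} Y.~Chen and A.~Wiebe, Non-realizability of 4091 topological
prismatoids, arXiv:2611.38348, 2026.

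\bibitem{EHRR} F.~Eisenbrand, N.~H\"{a}hnle, A.~Razborov, and T.~Rothvo{\ss},
Diameter of polyhedra: limits of abstraction, {\em Math. Oper. Res.} 35 (2010),
786--794.

\bibitem{Ha} T.~E.~Harris, A lower bound for the critical probability in a certain
percolation process, {\em Proc. Cambridge Philos. Soc.} 56 (1960), 13--20.

\bibitem{Ka} G.~Kalai, Upper bounds for the diameter and height of graphs of convex
polyhedra, {\em Discrete Comput. Geom.} 8 (1992), 363--372.

\bibitem{Po} G.~Kalai et al., Polymath 3: Polynomial Hirsch conjecture, blog
discussion, {\tt gilkalai.wordpress.com}, 2010.

\bibitem{KK} G.~Kalai and D.~J.~Kleitman, A quasi-polynomial bound for the diameter
of graphs of polyhedra, {\em Bull. Amer. Math. Soc.} 26 (1992), 315--316.

\bibitem{KlK} V.~Klee and P.~Kleinschmidt, The $d$-step conjecture and its
relatives, {\em Math. Oper. Res.} 12 (1987), 718--755.

\bibitem{LGY} T.~Liu, D.~Ge, and Y.~Ye, A curved-path refinement of the
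Kalai--Kleitman diameter bound, arXiv:2609.33434, 2026.

\bibitem{Sa1} F.~Santos, A counterexample to the Hirsch conjecture,
{\em Ann. of Math.} 176 (2012), 383--412.

\bibitem{Sa2} F.~Santos, Recent progress on the combinatorial diameter of polytopes
and simplicial complexes, {\em TOP} 21 (2013), 426--460.

\bibitem{Su} N.~Sukegawa, An asymptotically improved upper bound on the diameter of
polyhedra, {\em Discrete Comput. Geom.} 62 (2019), 690--699.

\bibitem{To} M.~J.~Todd, An improved Kalai-Kleitman bound for the diameter of a
polyhedron, {\em SIAM J. Discrete Math.} 28 (2014), 1944--1947.

\end{thebibliography}

\end{document}
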